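\documentclass[reqno]{article}
\usepackage[top=2.5cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}
\usepackage{lmodern,amssymb,amsmath,amsthm,enumitem,titlesec,parskip}
\usepackage{hyperref}
\titleformat{\section}[block]{\large\bfseries\filcenter}{\thesection.}{0.5em}{}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lproblem}{Problem}
\renewcommand{\thelproblem}{\Alph{lproblem}}
\setlist[enumerate]{label={\rm\textbf{(\roman*)}},leftmargin=1.25cm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
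\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\VN}{\mathcal{L}}
\newcommand{\sG}{\mathrm{G}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sgn}{\mathrm{sgn}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Endpoint estimates\\ from noncommutative Cotlar identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $T_m$ be a Fourier multiplier on a unimodular group whose symbol satisfies
the Cotlar condition of Gonz\'alez-P\'erez, Parcet and Xia. We prove that $T_m$
is of weak type $(1,1)$, with an absolute constant, and that
\[
  \big\| T_m : L_p(\VN\sG) \to L_p(\VN\sG) \big\|_{\mathrm{cb}}
  \leq \Big( \cot\frac{\pi}{2p^\ast} + 41 \Big) \|m\|_\infty,
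  \qquad p^\ast = \max\Big\{p, \frac{p}{p-1}\Big\}.
\]
Up to the additive constant, this is the norm of the classical Hilbert
transform. The bounds known before were of order $p^{\log_2(1+\sqrt2)}$ in
general and $p \log p$ on the free group. The proofs use only the Cotlar identity
for the operator and its adjoint, and they work in any semifinite von Neumann
algebra. In particular, the free Hilbert transforms of Mei and Ricard are of
weak type $(1,1)$, both on free groups and on amalgamated free products.
\end{abstract}

\section*{Introduction}

Three classical theorems describe the size of the Hilbert transform $H$ on the
line or the circle. It is bounded on $L_p$ for $1<p<\infty$ by M.~Riesz, it is
of weak type $(1,1)$ by Kolmogorov \cite{Kol}, and its norm was computed by
Pichorides \cite{Pic}:
\[
  \| H : L_p \to L_p \| = \cot \frac{\pi}{2p^\ast}
  = \frac{2}{\pi}\, p^\ast + \mathrm{O}\Big(\frac1{p^\ast}\Big),
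  \qquad p^\ast = \max\Big\{p, \frac{p}{p-1}\Big\}.
\]
The first of these has an algebraic proof, due to Cotlar \cite{Cot}, which
passes from $L_p$ to $L_{2p}$ by means of
\begin{equation}
  \label{eq:Classical}
  \tag{Classical Cotlar}
  (Hf)^2 = f^2 + 2 H ( f \, Hf ).
\end{equation}
The other two are usually derived from complex analysis, from Brownian motion
or, in the case of the weak type, from the Calder\'on--Zygmund decomposition.
There are noncommutative Hilbert transforms for which an identity like Cotlar's
is available while these tools are not. We will show that the identity already
implies Kolmogorov's theorem, and that it implies Pichorides' upper bound up to
an additive constant.

\textbf{Noncommutative Cotlar identities.}
Let $\sG$ be a locally compact unimodular group, always assumed second
countable, and let $\VN\sG$ be its von Neumann algebra with the Plancherel trace
$\tau$. A bounded measurable symbol $m:\sG \to \CC$ defines a Fourier multiplier
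$T_m : \lambda_g \mapsto m(g)\lambda_g$ on $L_2(\VN\sG)$. Mei and Ricard
\cite{MR} discovered that, on a free group, the multipliers whose symbol depends
only on the first letter of a reduced word satisfy a version of Cotlar's
identity. Gonz\'alez-P\'erez, Parcet and Xia \cite{GPX} then showed that, on any
$\sG$, that identity holds relative to a subgroup $\sG_0$ exactly when
\begin{equation}
  \label{eq:Symbol}
  \tag{$\widehat{\mathrm{Cotlar}}$}
  \big( m(g^{-1}) - m(h) \big) \big( m(gh) - m(g) \big) = 0
  \quad \text{for almost every } g \in \sG \setminus \sG_0, \ h \in \sG,
\end{equation}
and they produced many solutions from actions on tree-like spaces. Further
examples appear in \cite{LX1,PG}, and a variant for graph products in
\cite{LX2}.

For left $\sG_0$-invariant solutions, \cite[Theorem A]{GPX} bounds the norm of
$T_m$ on $L_p$ by a multiple of $(p^\ast)^\beta \|m\|_\infty$, where
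$\beta = \log_2(1+\sqrt2) = 1.27\ldots$ is the exponent obtained in \cite{MR}.
The exponent drops to $1$ when $m(g)\overline{m(g^{-1})}$ is constant off
$\sG_0$ \cite[Corollary 1.8]{GPX}. This covers the sign function of a
left-ordered group, for which the weak type follows from Randrianantoanina's
theorem on subdiagonal algebras \cite{Ran}, but it does not cover the free
Hilbert transforms. For those, the best bound we are aware of is
$\mathrm{O}(p \log p)$, due to Ga{\l}{\c a}zka and Os{\c e}kowski and reported in
\cite[Section 2]{GPX}. The natural semigroup $\mathrm{BMO}$ estimate is false
\cite[Appendix A]{MRX}, and \cite[Problem 2.3]{GPX} asks for endpoint spaces,
to be used instead of $L_{1,\infty}$ and $\mathrm{BMO}$, that give linear growth by
interpolation. Our main result shows that $L_{1,\infty}$ itself works, and it
identifies the leading term of the $L_p$ bound.

\begin{ltheorem}
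  \label{thm:A}
  Let $\sG_0$ be a closed subgroup of a locally compact unimodular group $\sG$,
  and let $m$ be a bounded, measurable, left $\sG_0$-invariant solution of
  \eqref{eq:Symbol}.
  \begin{enumerate}
    \item For every $f \in L_1(\VN\sG) \cap L_2(\VN\sG)$ and $t>0$,
    \[
      \tau\big( \1_{(t,\infty)}(|T_m f|) \big)
      \leq 2600 \, \|m\|_\infty \frac{\|f\|_1}{t}.
    \]
    \item For every $1<p<\infty$,
    \[
      \big\| T_m : L_p(\VN\sG) \to L_p(\VN\sG) \big\|
      \leq \Big( \cot\frac{\pi}{2p^\ast} + 41 \Big) \|m\|_\infty.
    \]
  \end{enumerate}
  The same bounds hold for $\Id \otimes T_m$ on $M_n \otimes \VN\sG$, for every $n$.
\end{ltheorem}

The hypotheses are those of \cite[Theorem A]{GPX}. The example $m = \sgn$ on
$\ZZ$ shows that the weak type cannot be replaced by the strong type, and that
(ii) is optimal up to the additive constant. We have not tried to optimize the
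numbers $2600$ and $41$.

\textbf{Cotlar operators.}
The group plays no role in the proof. Given a contraction $H$ on the
$L_2$-space of a semifinite von Neumann algebra $\M$, put
\begin{equation}
  \label{eq:Defect}
  \tag{Defect}
  R_H(f) = H(f) H(f)^\ast - H\big( f H(f)^\ast \big)
  - H\big( f H(f)^\ast \big)^\ast + H\big( H(f f^\ast)^\ast \big).
\end{equation}
We call $H$ a \emph{Cotlar operator} if $R_H$ vanishes, either identically or
modulo a subalgebra over which $H$ is modular; see Definition \ref{def:Cotlar}.
These are the assumptions of the extrapolation result
\cite[Proposition 1.3]{GPX}. We write $H^\dagger$ for the Hilbert space adjoint.

\begin{ltheorem}
  \label{thm:B}
  Let $H$ be a Cotlar operator on $L_2(\M)$.
  \begin{enumerate}
    \item If $H^\dagger$ is also a Cotlar operator, then
    $\|Hf\|_{1,\infty} \leq 2600 \, \|f\|_1$ for all $f \in L_1(\M) \cap L_2(\M)$.
    \item For $2 \leq p<\infty$ we have
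    $\| H : L_p(\M) \to L_p(\M) \| \leq \cot\frac{\pi}{2p^\ast} + 41$.
    If $H^\dagger$ is also a Cotlar operator, this holds for all $1<p<\infty$.
  \end{enumerate}
\end{ltheorem}

The idea behind (i) can be seen on the real line. Let $w \geq 0$ be bounded and
integrable, let $U = H^\dagger w = -Hw$, and let $\xi$ be the restriction of $U$ to
$\{|U| \leq s, \, w \leq s\}$. The Cauchy--Schwarz inequality and
\eqref{eq:Classical}, applied to $\xi$, give
\[
  \|\xi\|_2^4 = \Big( \int w \, H\xi \Big)^2
  \leq \|w\|_1 \int w \, (H\xi)^2
  = \|w\|_1 \int \big( w \, \xi^2 + 2 \, U \xi \, H\xi \big)
  \leq 3 s \, \|w\|_1 \|\xi\|_2^2 .
\]
Hence $|\{|U|>t\}| \leq |\{|U|>s\}| + (1/s + 3s/t^2)\|w\|_1$, and Kolmogorov's
inequality follows by taking $s = 2t$ and iterating. This computation relies on
$H^2=-\Id$. In general, the factor $w$ in the term $w \, \xi^2$ is replaced by
an iterated transform $W$ of $w$. It comes from the last term of
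\eqref{eq:Defect}, which is also responsible for the exponent $\beta$. The Cotlar
identity for $H^\dagger$, applied to $w^{1/2}$, expresses $W$ through
\emph{single} transforms of integrable elements, and this lets the iteration
close. For (ii) we use the same weighted inequality with finer test elements.

\textbf{Free Hilbert transforms.}
Theorem \ref{thm:B} applies to the operators for which the noncommutative
identity was introduced. Let $\M$ be a free product of finite von Neumann
algebras $(\M_k)_{k \geq 1}$, amalgamated over $\N$ with respect to
trace-preserving conditional expectations. Let $\EE$ be the expectation onto
$\N$, and let $L_k$ be the orthogonal projection onto the closed span of the reduced
words that begin in $\M_k$.

\begin{ltheorem}
  \label{thm:C}
  For any contractions $\varepsilon_k$ in the center of $\N$, the operator
  $H_\varepsilon = \varepsilon_0 \EE + \sum_{k \geq 1} \varepsilon_k L_k$ satisfies
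  \[
    \big\| H_\varepsilon : L_1(\M) \to L_{1,\infty}(\M) \big\| \leq 2600,
    \qquad
    \big\| H_\varepsilon : L_p(\M) \to L_p(\M) \big\|
    \leq \cot\frac{\pi}{2p^\ast} + 41
  \]
  for $1<p<\infty$. If $\FF$ is a countable free group, $m(e)=0$, and for $g \neq e$ the value
  $m(g) \in \{\pm1\}$ is a nonconstant function of the first letter of $g$, then $T_m$
  is of weak type $(1,1)$ and
  \[
    \cot\frac{\pi}{2p^\ast}
    \leq \big\| T_m : L_p(\VN\FF) \to L_p(\VN\FF) \big\|
    \leq \cot\frac{\pi}{2p^\ast} + 41 .
  \]
\end{ltheorem}

\textbf{What is left open.}
At the $L_\infty$ endpoint we obtain exponential integrability, see Corollary
\ref{cor:Calderon}, but we do not construct a space of $\mathrm{BMO}$ type. Nor have we
been able to remove the additive constant.

\begin{lproblem}
  Does Theorem \ref{thm:A}(ii) hold with $0$ in place of $41$?
\end{lproblem}

The answer is positive for $p^\ast \in \{2,4\}$, see Remark \ref{rmk:Four}. In
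the ordered setting, Long \cite{Long} has recently shown that the Hilbert
transform on $L_p(\RR;S_p)$ and the Schur multiplier $\sgn(j-k)$ have norm exactly
$\cot(\pi/2p^\ast)$.

\section{Cotlar identities and weights}

\textbf{Noncommutative integration.}
Throughout, $\M$ is a von Neumann algebra with a normal semifinite faithful
trace $\tau$. We write $L_p = L_p(\M,\tau)$, see \cite{PX}, as well as
$\langle f,g \rangle = \tau(f^\ast g)$ and $e^\perp = \1 - e$ for a projection $e$.
The distribution function and the singular numbers of a $\tau$-measurable
operator $f$ are
\[
  d_f(t) = \tau\big( \1_{(t,\infty)}(|f|) \big),
  \qquad
  \mu_s(f) = \inf\{ t \geq 0 : d_f(t) \leq s \},
\]
and $\|f\|_{1,\infty} = \sup_{t>0} t \, d_f(t) = \sup_{s>0} s \, \mu_s(f)$. We will
use the following standard facts \cite{FK}:
\[
  d_{f^\ast} = d_f, \qquad
  d_{f+g}(s+t) \leq d_f(s) + d_g(t) \quad (s,t \geq 0), \qquad
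  \|fg\|_1 \leq \int_0^\infty \mu_s(f) \, \mu_s(g) \, ds,
\]
and $\mu_s(\phi(|f|)) = \phi(\mu_s(f))$ for continuous increasing $\phi$ with
$\phi(0)=0$. We set $\D = L_2 \cap \M$. A \emph{weight} will mean a positive
element of $L_1 \cap \M$. Weights span a dense subspace of $L_1 \cap L_2$ and of $L_2$.

\textbf{The defect of a Cotlar operator.}
If $H$ is bounded on $L_2$ and $f \in \D$, then \eqref{eq:Defect} defines an
element $R_H(f)$ of $L_1 + L_2$. With $H_\op(f) = H(f^\ast)^\ast$, its last term
is $H H_\op(ff^\ast)$.

\begin{definition}[{after \cite{MR} and \cite[Definition 1.1]{GPX}}]
  \label{def:Cotlar}
  A linear contraction $H : L_2 \to L_2$ is a \emph{Cotlar operator} if one of the
  following holds.
  \begin{enumerate}
    \item $R_H(f) = 0$ for all $f \in \D$.
    \item There is a normal trace-preserving conditional expectation $\EE$ onto a
    von Neumann subalgebra $\N \subseteq \M$, on which $\tau$ is semifinite, such
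    that $H$ is left $\N$-modular, $H\EE = \EE H$, and $R_H(f) = \EE[R_H(f)]$ for all
    $f \in \D$.
  \end{enumerate}
\end{definition}

The next two lemmas are variants of \cite[Proposition 3.4 and Theorem 3.5]{MR}
and \cite[Lemma 1.2 and Proposition 1.3]{GPX}, in the form that we need.

\begin{lemma}
  \label{lem:Defect}
  Let $H$ be a Cotlar operator.
  \begin{enumerate}
    \item For $f \in \D$, the defect $R_H(f)$ is self-adjoint and
    $\|R_H(f)\|_1 \leq 4\|f\|_2^2$.
    \item For every weight $w$ there is a weight $\widetilde w$ such that
    $\|\widetilde w\|_r \leq 4 \|w\|_r$ for $1 \leq r \leq \infty$ and
    \[
      \tau\big( w \, R_H(f) \big) \leq \tau( \widetilde w \, f f^\ast )
      \quad \text{for all } f \in \D.
    \]
    \item $HH_\op = H_\op H$, and this operator commutes with $f \mapsto f^\ast$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  If $R_H=0$, then (i) and (ii) hold with $\widetilde w = 0$. In the relative
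  case, $H$ restricts to a left $\N$-modular contraction of $L_2(\N)$. There it is
  therefore right multiplication by a contraction $a \in \N$. Put $\eta = Hf$ and
  $x = \EE[ff^\ast]$. Then
  \[
    R_H(f) = \EE[\eta\eta^\ast] - \EE[f\eta^\ast] \, a
    - a^\ast \, \EE[\eta f^\ast] + a^\ast x a,
  \]
  which gives (i). For $n \in \N$ we have $\|n\eta\|_2 = \|H(nf)\|_2 \leq \|nf\|_2$,
  and so $\EE[\eta\eta^\ast] \leq x$. Expanding
  $\EE[(f+a^\ast\eta)(f+a^\ast\eta)^\ast] \geq 0$ shows that the two middle terms,
  with their signs, add up to at most $x + a^\ast x a$. Thus
  $R_H(f) \leq 2(x + a^\ast x a)$, and (ii) holds with
  $\widetilde w = 2(\EE[w] + a \, \EE[w] \, a^\ast)$.

  In both cases, (i) and \eqref{eq:Defect} show that $HH_\op$ sends weights to
  self-adjoint elements. By density it commutes with the involution, that is,
  $HH_\op = (HH_\op)_\op = H_\op H$.
\end{proof}

\begin{lemma}
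  \label{lem:Qualitative}
  A Cotlar operator is bounded on $L_p$ for $2 \leq p<\infty$, and its norm on
  $L_4$ is at most $4$.
\end{lemma}

\begin{proof}
  Suppose that $H$ has finite norm $c_p$ on $L_p$ for some $p \geq 2$. For $f \in \D$ and
  $\eta = Hf$ we have $f\eta^\ast \in L_2 \cap L_p$. Pairing \eqref{eq:Defect} with
  weights and using Lemma \ref{lem:Defect}(ii) gives
  \[
    \|\eta\|_{2p}^2 \leq 2 c_p \|f\eta^\ast\|_p + (c_p^2+4)\|f\|_{2p}^2 < \infty.
  \]
  By H\"older's inequality, $c_{2p} \leq c_p + (2c_p^2+4)^{1/2}$. In particular
  $c_4 \leq 1+\sqrt6$. The rest follows by induction and interpolation.
\end{proof}

\textbf{A weighted inequality.}
Given a Cotlar operator $H$ and a weight $w$, we use from now on the notation
\begin{equation}
  \label{eq:UW}
  U = H^\dagger(w), \qquad W = \widetilde w - H^\dagger(U^\ast).
\end{equation}
By Lemma \ref{lem:Qualitative} and duality, $U$ and $W$ belong to $L_r$ for every
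$1<r \leq 2$. Both parts of Theorem \ref{thm:B} will come from the following
inequality, through different choices of $\xi$.

\begin{proposition}
  \label{prp:Weighted}
  The element $W$ is self-adjoint and, for every $\xi \in \D$,
  \begin{equation}
    \label{eq:Weighted}
    \big\| w^{1/2} H(\xi) \big\|_2^2
    \leq 2 \Re \big\langle H(\xi), U^\ast \xi \big\rangle + \tau( W \xi\xi^\ast ).
  \end{equation}
\end{proposition}

\begin{proof}
  By Lemma \ref{lem:Defect}(iii), the operator
  $(HH_\op)^\dagger = (H_\op H)^\dagger = H^\dagger (H^\dagger)_\op$ commutes with the
  involution. Its value at $w$ is $H^\dagger(U^\ast)$, which is thus self-adjoint, and
  \[
    \tau\big( w \, HH_\op(\xi\xi^\ast) \big) = \tau\big( H^\dagger(U^\ast) \, \xi\xi^\ast \big).
  \]
  With $\eta = H\xi$ we also have $\tau(w\eta\eta^\ast) = \|w^{1/2}\eta\|_2^2$ and
  $\tau(w H(\xi\eta^\ast)) = \tau(U^\ast\xi\eta^\ast) = \langle \eta, U^\ast\xi \rangle$.
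  Substitute these three expressions in
  $\tau(w R_H(\xi)) \leq \tau(\widetilde w \xi\xi^\ast)$.
\end{proof}

\section{The weak type \texorpdfstring{$(1,1)$}{(1,1)} inequality}

We first estimate the part of $U$ on which $U$ and $W$ are both bounded.

\begin{lemma}
  \label{lem:Truncation}
  Let $s>0$ and let $q \in \M$ be a projection with $\|qU\|_\infty \leq s$ and
  $\|qWq\|_\infty \leq 3s$. Then $\|qU\|_2^2 \leq 5 s \|w\|_1$.
\end{lemma}

\begin{proof}
  Take $\xi = qU \in \D$. Since $U^\ast\xi = \xi^\ast\xi$, we have
  $\|U^\ast\xi\|_2 \leq s\|\xi\|_2$. Moreover
  $\tau(W\xi\xi^\ast) = \tau(qWq \, \xi\xi^\ast) \leq 3s\|\xi\|_2^2$. So
  \eqref{eq:Weighted} gives $\|w^{1/2}H\xi\|_2^2 \leq 5s\|\xi\|_2^2$, and therefore
  \[
    \|\xi\|_2^2 = \langle U, \xi \rangle
    = \big\langle w^{1/2}, w^{1/2} H\xi \big\rangle
    \leq \|w\|_1^{1/2} (5s)^{1/2} \|\xi\|_2. \qedhere
  \]
\end{proof}

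The hypothesis on the adjoint enters only through the next lemma.

\begin{lemma}
  \label{lem:Single}
  Suppose that $H^\dagger$ is also a Cotlar operator. Then
  $W = z - H^\dagger(y) - H^\dagger(y)^\ast$, where $z = z^\ast$ and
  \[
    \|z\|_1 \leq 9\|w\|_1, \qquad \|y\|_1 \leq \|w\|_1, \qquad \|y\|_2 \leq 4\|w\|_2.
  \]
\end{lemma}

\begin{proof}
  Put $\zeta = H^\dagger(w^{1/2})$ and $y = w^{1/2}\zeta^\ast$. By definition of the defect,
  \[
    R_{H^\dagger}(w^{1/2})
    = \zeta\zeta^\ast - H^\dagger(y) - H^\dagger(y)^\ast + H^\dagger(U^\ast).
  \]
  Hence the formula holds with
  $z = \widetilde w + \zeta\zeta^\ast - R_{H^\dagger}(w^{1/2})$. The $L_1$ estimates
  follow from Lemma \ref{lem:Defect} and $\|\zeta\|_2^2 \leq \|w\|_1$. Finally, Lemma
  \ref{lem:Qualitative} for $H^\dagger$ gives
  $\|y\|_2 \leq \|w^{1/2}\|_4 \|\zeta\|_4 \leq 4\|w\|_2$.
\end{proof}

We conclude by absorption, as one does with good-$\lambda$ inequalities. A small
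$L_2$ term makes the constant to be absorbed finite from the outset.

\begin{proof}[Proof (of Theorem \ref{thm:B}{\rm (i)})]
  The hypothesis is symmetric, so it is enough to treat $S = H^\dagger$. Fix
  $\epsilon>0$, write
  \[
    N_t(f) = \frac{\|f\|_1}{t} + \epsilon \, \frac{\|f\|_2^2}{t^2},
  \]
  and let $A$ be the least constant such that
  \begin{equation}
    \label{eq:Apriori}
    d_{Sf}(t) \leq A \, N_t(f) \quad \text{for all } f \in L_1 \cap \M, \ t>0.
  \end{equation}
  Chebyshev's inequality shows that $A \leq 1/\epsilon$. Estimate \eqref{eq:Apriori}
  extends to $f \in L_1 \cap L_2$: take $f_n \in L_1 \cap \M$ converging to $f$ in both
  norms, and let $n \to \infty$ and then $\sigma \to 0^+$ in
  $d_{Sf}(t) \leq d_{Sf_n}(t-\sigma) + \sigma^{-2}\|f-f_n\|_2^2$.

  Let $w$ be a weight, so that $U = Sw$, and let $y,z$ be given by Lemma
  \ref{lem:Single}. For $t>0$, put $s = 32 \, t$ and
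  \[
    q = \1_{[0,s]}\big(|U^\ast|\big) \wedge \1_{[0,s]}\big(|(Sy)^\ast|\big)
    \wedge \1_{[0,s]}\big(|z|\big).
  \]
  Each of $qU$, $q \, Sy$ and $qz$ has operator norm at most $s$, so Lemma
  \ref{lem:Truncation} applies. Splitting $U = q^\perp U + qU$ and using
  \eqref{eq:Apriori} for $w$ and $y$, we get
  \begin{align*}
    d_{Sw}(t)
    &\leq \tau(q^\perp) + \frac{\|qU\|_2^2}{t^2}
    \leq d_{Sw}(s) + d_{Sy}(s) + \frac{9\|w\|_1}{s} + \frac{5s\|w\|_1}{t^2} \\
    &\leq A \Big( \frac{\|w\|_1}{16 \, t} + \frac{17 \, \epsilon \, \|w\|_2^2}{1024 \, t^2} \Big)
    + 161 \, \frac{\|w\|_1}{t}.
  \end{align*}
  Any $f \in L_1 \cap \M$ can be written as $\sum_{j=0}^3 i^j w_j$, where the weights
  $w_j$ are the positive and negative parts of its real and imaginary parts. They satisfy
  $\sum_j \|w_j\|_1 \leq 2\|f\|_1$ and $\sum_j \|w_j\|_2^2 = \|f\|_2^2$. Therefore
  \[
    d_{Sf}(4t) \leq \sum_{j=0}^3 d_{Sw_j}(t)
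    \leq A \Big( \frac{\|f\|_1}{8t} + \frac{\epsilon \|f\|_2^2}{32 \, t^2} \Big)
    + 322 \, \frac{\|f\|_1}{t}
    \leq \Big( \frac{A}{2} + 1288 \Big) N_{4t}(f).
  \]
  Since $A$ is finite and minimal, $A \leq 2576$. This bound does not depend on
  $\epsilon$, and we let $\epsilon \to 0$.
\end{proof}

\textbf{Singular numbers.}
The weak type of $H$ and $H^\dagger$ yields the rearrangement inequality that is
familiar for the classical Hilbert transform. This kind of deduction is known,
see \cite{STZ}, and we include the short argument.

\begin{corollary}
  \label{cor:Calderon}
  If $H$ and $H^\dagger$ are Cotlar operators then, with an absolute constant $C$,
  \[
    \mu_t(Hf) \leq C \Big( \frac1t \int_0^t \mu_s(f) \, ds
    + \int_t^\infty \mu_s(f) \, \frac{ds}{s} \Big),
    \qquad f \in L_2, \ t>0.
  \]
  In particular, if $\tau(\1)=1$, then
  $\mu_t(Hf) \leq C (1+\log\frac1t) \|f\|_\infty$ for $0<t<1$.
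\end{corollary}

\begin{proof}
  Denote by $I(t)$ the expression in parentheses, so that
  $\mu_t(f) \leq I(t) \leq 2 I(2t)$. Truncating $|f|$ at height $\mu_t(f)$ gives $f = f_1+f_2$ with
  $\|f_1\|_1 \leq t I(t)$ and $\mu_s(f_2) = \min\{\mu_s(f),\mu_t(f)\}$. Theorem
  \ref{thm:B}(i) gives $\mu_t(Hf_1) \leq 2600 \, I(t)$. If $\|g\|_\infty \leq 1$ and
  $\|g\|_1 \leq t$, then $\mu_s(H^\dagger g) \leq \min\{ (t/s)^{1/2}, 2600 \, t/s \}$, and so
  \[
    |\langle g, Hf_2 \rangle|
    \leq \int_0^\infty \mu_s(H^\dagger g) \, \mu_s(f_2) \, ds
    \leq 2t \, \mu_t(f) + 2600 \, t \int_t^\infty \mu_s(f) \, \frac{ds}{s}.
  \]
  The supremum of the left side over such $g$ is
  $\int_0^t \mu_s(Hf_2) \, ds \geq t \, \mu_t(Hf_2)$. Thus
  $\mu_{2t}(Hf) \leq \mu_t(Hf_1) + \mu_t(Hf_2) \leq C I(2t)$.
\end{proof}

\section{The \texorpdfstring{$L_p$}{Lp} constant}

In this section only $H$ is assumed to be a Cotlar operator. We fix
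\[
  0<\delta \leq \tfrac1{12}, \qquad r = 1+\delta,
\]
and a weight $w$ with $\|w\|_r = 1$, and we keep the notation \eqref{eq:UW}. Our aim is
to estimate $\|U\|_r$ with the exact leading term, and the positive part $W_+$ of $W$ with
the right order. The exponent conjugate to $r$ is $r/\delta$, so H\"older's inequality reads
$|\tau(xZ^\delta)| \leq \|x\|_r \|Z\|_r^\delta$ for $Z \geq 0$.

\textbf{Testing on projections.}
The factor $\delta$ in the second estimate below is what prevents $W$ from
contributing to the leading term.

\begin{lemma}
  \label{lem:Projections}
  The following hold.
  \begin{enumerate}
    \item $\|W_-\|_r \leq 2\|U\|_r$.
    \item If $Z \in L_r$ is positive and $UU^\ast \leq Z^2$, then
    $\tau(WZ^\delta) \leq \big( 8 + 3\delta\|Z\|_r \big) \|Z\|_r^\delta$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $e$ be a projection of finite trace. Taking $\xi = e$ in \eqref{eq:Weighted} gives
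  \begin{equation}
    \label{eq:Projection}
    0 \leq 2\Re\langle He, U^\ast e \rangle + \tau(We).
  \end{equation}
  For (i), take $t>0$ and $e = \1_{(2t,\infty)}(W_-) \wedge \1_{[0,t]}(|U^\ast|)$. Then
  $\|U^\ast e\|_2 \leq t \, \tau(e)^{1/2}$, so \eqref{eq:Projection} yields
  $\tau(W_-e) = -\tau(We) \leq 2t \, \tau(e)$. As $e \leq \1_{(2t,\infty)}(W_-)$, this forces
  $e=0$. Hence $\1_{(2t,\infty)}(W_-)$ is equivalent to a subprojection of
  $\1_{(t,\infty)}(|U^\ast|)$. Thus $d_{W_-}(2t) \leq d_U(t)$ for all $t$, which proves (i).

  For (ii), note that
  $\langle He, U^\ast \rangle = \langle e, H^\dagger(U^\ast) \rangle
  = \tau(\widetilde w e) - \tau(We)$.
  Writing $U^\ast e = U^\ast - U^\ast e^\perp$ in \eqref{eq:Projection} therefore reverses the
  sign of $\tau(We)$:
  \[
    \tau(We) \leq 2\tau(\widetilde w e) - 2\Re\langle He, U^\ast e^\perp \rangle
    \leq 2\tau(\widetilde w e) + t \, \tau(e) + \frac1t \|U^\ast e^\perp\|_2^2
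  \]
  for every $t>0$. Choose $e = e_t = \1_{(t,\infty)}(Z)$, for which
  $\|U^\ast e_t^\perp\|_2^2 \leq \tau(Z^2 e_t^\perp)$, and integrate against
  $\delta \, t^{\delta-1} dt$. Fubini's theorem applies because $\tau(|W|Z^\delta)<\infty$, and we obtain
  \[
    \tau(WZ^\delta) \leq 2\tau(\widetilde w Z^\delta)
    + \delta \Big( \frac{1}{1+\delta} + \frac{1}{1-\delta} \Big) \|Z\|_r^r.
  \]
  It remains to use $\|\widetilde w\|_r \leq 4$ and $2/(1-\delta^2) \leq 3$.
\end{proof}

\textbf{Testing on resolvents.}
In the classical theory, and in \cite{Ran}, the conjugate of a positive $w$ is
estimated through resolvents of the analytic element $w+iHw$. We have no
analytic functional calculus here, but those resolvents suggest the test element
in the next proof.

\begin{proposition}
  \label{prp:Positive}
  We have $\displaystyle \|U\|_r \leq \frac{2}{\pi\delta} + 11$.
\end{proposition}

\begin{proof}
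  For $t>0$, put
  \[
    \xi = \xi_t = t \, U \big( t^2+|U|^2 \big)^{-1} \in \D, \qquad
    k = k_t = |U|^2 \big( t^2+|U|^2 \big)^{-1} \in L_1 \cap \M, \qquad \eta = H\xi.
  \]
  Then $U^\ast\xi = tk$, $\langle \eta,w \rangle = \langle \xi,U \rangle = t \, \tau(k)$ and
  $\|\eta\|_2^2 \leq \|\xi\|_2^2 = \tau(k-k^2)$. Adding these relations to
  \eqref{eq:Weighted} and completing the square, we find
  \begin{align*}
    2t \, \tau(k)
    &\leq 2\Re\langle \eta, w+tk \rangle - \big\| (t+w)^{1/2}\eta \big\|_2^2
      + t \, \tau(k-k^2) + \tau(W\xi\xi^\ast) \\
    &\leq \big\| (t+w)^{-1/2}(w+tk) \big\|_2^2 + t \, \tau(k-k^2) + \tau(W\xi\xi^\ast).
  \end{align*}
  Since $t^2(t+w)^{-1} = t - tw(t+w)^{-1}$, the squared norm in the last line equals
  $Q(t) + t \, \tau(k^2)$, where
  \[
    Q(t) = \tau\Big( \frac{w^2}{t+w} \Big) + \tau\Big( \frac{tw}{t+w} \, (2k-k^2) \Big).
  \]
  We have shown that
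  \begin{equation}
    \label{eq:Resolvent}
    t \, \tau(k_t) \leq Q(t) + \tau(W\xi_t\xi_t^\ast).
  \end{equation}
  We integrate each of the three terms against $t^{\delta-1}dt$. Write $B = \|U\|_r$,
  which is finite. First,
  \[
    \int_0^\infty t^\delta \tau(k_t) \, dt
    = B^r \int_0^\infty \frac{x^\delta}{1+x^2} \, dx
    = \frac{\pi B^r}{2\cos(\pi\delta/2)} \geq \frac{\pi}{2} B^r .
  \]
  Next, let $a = a(s) = \mu_s(w)$ and $b = b(s) = \mu_s(U)$. The operators $tw(t+w)^{-1}$ and
  $2k-k^2 = \1-(\1-k)^2$ are increasing functions, vanishing at zero, of $w$ and $|U|$
  respectively. Hence
  \begin{align*}
    Q(t)
    &\leq \int_0^\infty a \, \Big[ 1 - \frac{t}{t+a} \Big( \frac{t^2}{t^2+b^2} \Big)^2 \Big] ds \\
    &\leq \int_0^\infty a \, \Big[ 1 - \Big( \frac{t}{t+a+b} \Big)^5 \Big] ds
    \leq \int_0^\infty a \, \min\Big\{ 1, \frac{5(a+b)}{t} \Big\} \, ds,
  \end{align*}
  and consequently
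  \[
    \int_0^\infty t^{\delta-1} Q(t) \, dt
    \leq \frac{5^\delta}{\delta(1-\delta)} \int_0^\infty a \, (a+b)^\delta \, ds
    \leq \frac{5^\delta (1+B)^\delta}{\delta(1-\delta)}.
  \]
  Finally, $\xi_t\xi_t^\ast = t^2|U^\ast|^2(t^2+|U^\ast|^2)^{-2}$ and
  $\tau(|W| \, |U^\ast|^\delta)<\infty$, so
  \[
    \int_0^\infty t^{\delta-1} \tau(W\xi_t\xi_t^\ast) \, dt
    = \kappa \, \tau\big( W|U^\ast|^\delta \big),
    \qquad
    \kappa = \int_0^\infty \frac{x^{1+\delta}}{(1+x^2)^2} \, dx
    \leq \frac{1-\delta}{2} + \frac{\pi\delta}{4} \leq 1.
  \]
  By Lemma \ref{lem:Projections}(ii) with $Z = |U^\ast|$, this term is at most
  $(8+3\delta B)B^\delta$.

  We may assume that $B \geq 1$. Inserting the three estimates in \eqref{eq:Resolvent} and
  dividing by $B^\delta$ gives
  \[
    \Big( \frac{\pi}{2} - 3\delta \Big) B
    \leq \frac{10^\delta}{\delta(1-\delta)} + 8 \leq \frac1\delta + 12,
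  \]
  where $10^\delta/(1-\delta) \leq 1+4\delta$ holds on $[0,\frac1{12}]$ by convexity. Thus
  \[
    B \leq \frac{2}{\pi\delta} + \frac{12+6/\pi}{\pi/2-3\delta}
    \leq \frac{2}{\pi\delta} + 11. \qedhere
  \]
\end{proof}

Although $W$ involves two applications of $H^\dagger$, its norm is of no larger order
than that of $U$.

\begin{lemma}
  \label{lem:Wplus}
  We have $\|W_+\|_r \leq 5\|U\|_r + 20$.
\end{lemma}

\begin{proof}
  Write $B = \|U\|_r$ and $D = \|W_+\|_r$. Both are finite, and we may assume that $D>B$.
  Let $Z = (UU^\ast + W_+^2)^{1/2}$. Its $L_r$-norm is that of the row matrix with entries
  $U$ and $W_+$, so $\|Z\|_r \leq B+D \leq 2D$. Operator monotonicity of $x^{\delta/2}$ gives
  $W_+^\delta \leq Z^\delta$. By both parts of Lemma \ref{lem:Projections},
  \[
    D^r \leq \tau(W_+Z^\delta) = \tau(WZ^\delta) + \tau(W_-Z^\delta)
    \leq (8 + 6\delta D + 2B)(2D)^\delta.
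  \]
  Since $2^\delta \leq 1.06$ and $6\delta \leq \frac12$, we get $0.47 \, D \leq 1.06 \, (8+2B)$,
  and the claim follows.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:B}{\rm (ii)})]
  Suppose first that $p \geq 26$. Let $\delta = 2/(p-2) \leq \frac1{12}$, so that $r = 1+\delta$
  is conjugate to $p/2$, and put $B_0 = p/\pi + 11$. Take $f \in \D$ with $\|f\|_p = 1$. The
  number $x = \|Hf\|_p$ is finite by Lemma \ref{lem:Qualitative}. If $w$ is a weight with
  $\|w\|_r = 1$, then \eqref{eq:Weighted} with $\xi = f$, Proposition \ref{prp:Positive} and Lemma
  \ref{lem:Wplus} give
  \[
    \tau\big( w \, H(f)H(f)^\ast \big) \leq 2\|U\|_r \, x + \|W_+\|_r
    \leq 2B_0 \, x + 5B_0 + 20.
  \]
  The supremum of the left side over $w$ is $x^2$. As $B_0 \geq 11$, it follows that
  \[
    x \leq B_0 + \big( B_0^2+5B_0+20 \big)^{1/2} \leq 2B_0+3 = \frac{2p}{\pi} + 25
    \leq \cot\frac{\pi}{2p} + 26.
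  \]
  In the last step we used $\cot\theta \geq \theta^{-1}\cos\theta \geq \theta^{-1}-\theta/2$ for
  $0<\theta \leq \pi/4$. For $2 \leq p \leq 26$, interpolation between $L_2$ and $L_{26}$ bounds
  the norm by $52/\pi + 25 < 42 \leq \cot(\pi/2p)+41$. If $H^\dagger$ is a Cotlar operator too, the
  range $1<p<2$ follows by duality.
\end{proof}

\begin{remark}
  \label{rmk:Four}
  On $L_4$ Cotlar's original argument gives the exact constant, also in the relative case.
  Let $\eta = Hf$ and $\EE^\perp = \Id - \EE$, with $\EE=0$ if $R_H$ vanishes identically. Then
  \[
    \eta\eta^\ast = \EE^\perp\big[ H(f\eta^\ast) + H(f\eta^\ast)^\ast \big]
    + \Big( \EE[\eta\eta^\ast] - HH_\op\EE^\perp[ff^\ast] \Big).
  \]
  The two terms in parentheses are orthogonal and $0 \leq \EE[\eta\eta^\ast] \leq \EE[ff^\ast]$, so
  their difference has $L_2$-norm at most $\|ff^\ast\|_2$. Hence
  $\|\eta\|_4^2 \leq 2\|f\|_4\|\eta\|_4 + \|f\|_4^2$, and the norm of $H$ on $L_4$ is at most
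  $1+\sqrt2 = \cot(\pi/8)$.
\end{remark}

\section{Multipliers and free products}

\textbf{Fourier multipliers.}
To deduce Theorem \ref{thm:A} we need the computation of \cite[Theorem 1.4]{GPX},
which we repeat with matrix coefficients.

\begin{proof}[Proof (of Theorem \ref{thm:A})]
  Normalize $\|m\|_\infty = 1$, and let $\M = M_n \otimes \VN\sG$ and $H = \Id \otimes T_m$. By
  Plancherel's theorem $H$ is a contraction on $L_2$, with adjoint $\Id \otimes T_{\overline m}$. The
  symbol $\overline m$ satisfies the same hypotheses as $m$. In view of Theorem \ref{thm:B}, it
  is then enough to check that $H$ is a Cotlar operator.

  An element $f$ of $L_1+L_2$ is determined by its Fourier coefficients
  $\widehat f : \sG \to M_n$. For $f_1,f_2 \in L_2$ we have
  \[
    (f_1^\ast)^\wedge(g) = \widehat{f_1}(g^{-1})^\ast, \qquad
    (f_1f_2^\ast)^\wedge(g) = \int_\sG \widehat{f_1}(gh) \, \widehat{f_2}(h)^\ast \, dh.
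  \]
  In particular $H_\op$ has symbol $\overline{m(g^{-1})}$. Since
  $H(fH(f)^\ast)^\ast = H_\op(H(f)f^\ast)$, we obtain for $f \in \D$ and almost every $g$
  \[
    R_H(f)^\wedge(g) = \int_\sG \big( m(gh)-m(g) \big) \,
    \overline{\big( m(h)-m(g^{-1}) \big)} \, \widehat f(gh) \, \widehat f(h)^\ast \, dh.
  \]
  By \eqref{eq:Symbol}, this vanishes almost everywhere off $\sG_0$. A closed subgroup is either
  null or open. If $\sG_0$ is null, then $R_H(f)=0$. If it is open, the multiplier with symbol
  $\1_{\sG_0}$ is the trace-preserving conditional expectation $\EE$ onto
  $\N = M_n \otimes \VN\sG_0$. It commutes with $H$ and fixes $R_H(f)$, and $H$ is left
  $\N$-modular because $m$ is left $\sG_0$-invariant.
\end{proof}

The symbols that Gonz\'alez-P\'erez, Parcet and Xia attach to an action on a uniquely
arcwise connected space satisfy the hypotheses of Theorem \ref{thm:A}, in both of their
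models \cite[Proposition 2.1]{GPX}. The corresponding multipliers therefore map
$L_1(\VN\sG)$ into $L_{1,\infty}(\VN\sG)$, and their $L_p$-norms grow at most linearly
in $p^\ast$. This settles the $L_1$ side of \cite[Problem 2.3]{GPX}, together with the
growth rate asked for there.

\textbf{Amalgamated free products.}
Here the required identity is the original one of Mei and Ricard.

\begin{proof}[Proof (of Theorem \ref{thm:C})]
  The projections $\EE$ and $L_k$ are mutually orthogonal and $\N$-bimodular. So
  $H = H_\varepsilon$ is a left $\N$-modular contraction on $L_2$ that commutes with $\EE$, and
  its adjoint is $H_{\varepsilon^\ast}$. By \cite[Propositions 3.1 and 3.2]{MR}, we have
  $(\Id-\EE)R_H(f) = 0$ for every $f$ in the algebraic free product. Given $f \in \M$,
  Kaplansky's density theorem provides a bounded net $(f_\alpha)$ in the algebraic free product that converges to
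  $f$ in the strong-$\ast$ topology. Then $Hf_\alpha$, $f_\alpha H(f_\alpha)^\ast$ and
  $f_\alpha f_\alpha^\ast$ converge in $L_2$ to the corresponding expressions for $f$, and so
  $R_H(f_\alpha) \to R_H(f)$ in $L_1$. Thus $H_\varepsilon$ and $H_{\varepsilon^\ast}$ are Cotlar
  operators, and Theorem \ref{thm:B} applies.

  On a free group, if $g \neq e$ and $gh$ does not begin with the first letter of $g$, then $h$
  begins with the reduced word $g^{-1}$. Hence $m$ satisfies \eqref{eq:Symbol} with
  $\sG_0 = \{e\}$, as observed in \cite{GPX}, and the upper bounds follow from Theorem
  \ref{thm:A}. For the lower bound, choose letters $a,b$, among the generators and their
  inverses, with $m(a)=1$ and $m(b)=-1$. The word $g = ab^{-1}$ is cyclically reduced, so
  $m(g^n) = \sgn(n)$ for all $n \in \ZZ$. On the subspace
  $L_p(\VN\langle g \rangle) \cong L_p(\TT)$, the operator $T_m$ is thus a unimodular multiple of
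  the classical Hilbert transform, whose norm is $\cot(\pi/2p^\ast)$ by \cite{Pic}.
\end{proof}

\end{document}
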